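\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{prob}[lem]{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\title[Cartan's theorem on complete K\"ahler manifolds]{Cartan's second main theorem, Wronskian tensors, and Ricci curvature on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Cartan's second main theorem for linearly nondegenerate meromorphic maps from an arbitrary complete noncompact K\"ahler manifold to projective space. There is no condition on the rank or the growth of the map, and the source enters only through a lower bound for its Ricci curvature. We also extend Ru's theorem on hypersurfaces to such sources. When the Ricci curvature is nonnegative, we obtain the classical defect relation and the theorems of Borel, Fujimoto and Green, and we show that holomorphic functions of polynomial growth parametrize rationally connected varieties. The proofs use a tensor-valued Wronskian, which is estimated by first derivatives of the osculating maps.
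\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected, complete, noncompact K\"ahler manifold of complex dimension $n$, with Laplace--Beltrami operator $\Delta$. Fix $o\in M$, let $\rho$ be the distance from $o$, and put $B_r=\{\rho<r\}$. After rescaling, we may assume that the injectivity radius at $o$ is greater than $1$. Let $g_r$ be the minimal positive Green function of $-\Delta$ on $B_r$ with pole $o$, extended by zero. For a positive Radon measure $\eta$ and $r\ge1$, set
\[
\av{\eta}_r=\int_M (g_r-g_1)\,d\eta .
\]
This is finite and nondecreasing in $r$. We identify locally integrable functions with measures using the volume form.

A meromorphic map $f\colon M\dashrightarrow\PP^m$ is locally given by a tuple $F=(F_0,\dots,F_m)$ of holomorphic functions without common factor, and its energy density $e_f=\Delta\log|F|$ is a nonnegative, locally integrable function on $M$. An effective divisor $Z$ with local equation $u=0$ defines the measure $\nu_Z=\Delta\log|u|$, which is $2\pi$ times the area measure of $Z$, counted with multiplicity. For a hypersurface $D\subset\PP^m$ not containing the image of $f$, the \emph{characteristic} and \emph{counting functions} are
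\[
T_f(r)=\av{e_f}_r,\qquad N_f(r,D)=\av{\nu_{f^*D}}_r .
\]
We write $N_f^{[\ell]}(r,D)$ when each multiplicity of $f^*D$ greater than $\ell$ is replaced by $\ell$. For $M=\CC^n$ these are the usual Nevanlinna functions.

Suppose that $f$ is \emph{linearly nondegenerate}, meaning that its image lies in no hyperplane, and let $H_1,\dots,H_q$ be hyperplanes in general position. For $M=\CC$, Cartan \cite{Ca} proved that
\[
(q-m-1)\,T_f(r)\le\sum_{j=1}^q N_f^{[m]}(r,H_j)+o(T_f(r)) \tag{$*$}
\]
outside an exceptional set of radii. We consider the corresponding problem on $M$.

\begin{prob}\label{prob}
Prove $(*)$ on a complete K\"ahler manifold, with an error term controlled by its curvature. In particular, if $\Ric\ge0$, must a holomorphic map $M\to\PP^m$ that omits $m+2$ hyperplanes in general position be linearly degenerate?
\end{prob}

Cartan's proof rests on the Wronskian of $F_0,\dots,F_m$ and on estimates for the logarithmic derivatives $F_i^{(k)}/F_i$. A general $M$ offers no holomorphic vector fields with which to differentiate. Iterating the covariant derivative destroys holomorphicity and brings in the full curvature tensor and its derivatives. The cases of Problem \ref{prob} that we know to have been treated avoid this difficulty in one of three ways.

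\subsection{Global coordinates}
On $\CC^n$ one can use generalized Wronskians formed from partial derivatives, together with Vitter's lemma on the logarithmic derivative \cite{Vi}. Fujimoto \cite{Fu2} used generalized Wronskians to prove non-integrated defect relations on complete K\"ahler manifolds covered by a ball.

\subsection{Parabolic manifolds}
Stoll \cite{St} extended the method of associated curves of Ahlfors \cite{Ah} to manifolds with a parabolic exhaustion. The associated maps are formed with the help of a holomorphic $(n-1)$-form, whose growth must be controlled. A K\"ahler metric does not come with such an exhaustion or such a form.

\subsection{Maps for which one derivative suffices}
When $m=1$, Yau's Schwarz lemma \cite{Ya} answers the question in Problem \ref{prob}, and Atsuji \cite{At} proved a second main theorem on complete K\"ahler manifolds. Dong \cite{Do1,Do2,Do3} has developed the theory of Carlson and Griffiths \cite{CG} on such manifolds, in particular when $\Ric\ge0$. That theory concerns maps whose rank equals the dimension of the target, so that a Jacobian takes the place of the Wronskian and a first-order logarithmic derivative lemma is enough.

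\medskip

Our approach is to differentiate only those sections whose derivative is a tensor. The linear forms that vanish to order at least $j$ at a moving point of $M$ form a vector bundle $V_j$ over a dense open set, and on $V_j$ the $j$th derivative is intrinsic. The determinants of these derivatives multiply to a global holomorphic tensor $W$. Since $W$ is covariant, the Ricci curvature bounds $\Delta\log\|W\|$ from below. On the other hand, the $j$th derivative on $V_j$ factors through the \emph{first} derivatives of the maps $x\mapsto V_i(x)$, and this bounds $W$ from above.

To state the result, let $0=a_0\le a_1\le\dots\le a_m$ be the vanishing orders of hyperplane sections at a general point of $M$, with $j$ listed $\rk(V_j/V_{j+1})$ times, and put
\[
\ell=a_m,\qquad \omega=a_0+\dots+a_m .
\]
We will see that $\ell\le m+1-\rk f$ and $m\le\omega\le\binom{m+1}{2}$, where $\rk f$ is the generic rank of $df$. Choose a continuous function $\theta\ge0$ on $M$ with $\Ric\ge-\theta$, and set
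\[
R(r)=\av{\theta}_r,\quad K(r)=r^2\sup_{B_{2r}}\theta,\quad
S_f(r)=\log\big(2+T_f(r)+R(r)+K(r)\big).
\]

\begin{thmA}
Let $f\colon M\dashrightarrow\PP^m$ be linearly nondegenerate, with $m\ge1$, and let $H_1,\dots,H_q$ be hyperplanes in general position, with $q\ge0$. For all $r\ge1$ outside a set of finite logarithmic measure,
\[
(q-m-1)\,T_f(r)+\omega\log r\le\sum_{j=1}^qN_f^{[\ell]}(r,H_j)+\omega R(r)+O(S_f(r)).
\]
\end{thmA}

The proof occupies the next three sections. In \S\ref{s:jensen} we construct a substitute for the harmonic measure of a geodesic sphere, using only the Laplacian comparison theorem. In \S\ref{s:wronskian} we define $W$ and estimate it pointwise. We integrate this estimate in \S\ref{s:smt}, where we also give examples of asymptotic equality. The integrated estimate is flexible enough to handle hypersurfaces, and it yields the following extension of Ru's theorem for $M=\CC$ \cite{Ru}.

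\begin{thmB}
Let $f\colon M\dashrightarrow\PP^m$ be a meromorphic map whose image has Zariski closure $X$ of dimension $k\ge1$. Let $D_1,\dots,D_q$ be hypersurfaces of degrees $d_1,\dots,d_q$, none containing $X$, such that no $k+1$ of them have a common point on $X$. For each $\varepsilon>0$ there is a constant $C$ such that
\[
(q-k-1-\varepsilon)\,T_f(r)\le\sum_{j=1}^q\frac{N_f(r,D_j)}{d_j}+C\big(R(r)+\log(2+K(r))\big)
\]
for all $r\ge1$ outside a set of finite logarithmic measure.
\end{thmB}

When $\Ric\ge0$ we may take $R=K=0$. No assumption on volume growth or parabolicity remains, and the question in Problem \ref{prob} has a positive answer.

\begin{cor}\label{c:borel}
Suppose that $\Ric\ge0$.
\begin{enumerate}[(a)]
\item With $f$ and $H_j$ as in Theorem A,
\[
\sum_{j=1}^q\Big(1-\limsup_{r\to\infty}\frac{N_f^{[\ell]}(r,H_j)}{T_f(r)}\Big)\le m+1 .
\]
\item Nowhere vanishing holomorphic functions on $M$, no two of which are proportional, are linearly independent.
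\item If a holomorphic map $M\to\PP^m$ omits $m+p$ hyperplanes in general position, with $p\ge1$, then its image lies in a linear subspace of dimension at most $m/p$. In particular, a map omitting $2m+1$ such hyperplanes is constant.
\end{enumerate}
\end{cor}

For $M=\CC^n$, part (b) is Borel's lemma and part (c) is due to Fujimoto \cite{Fu1} and Green \cite{Gr}. Our last result concerns maps of slow growth. For a meromorphic map to a compact K\"ahler manifold we put $T_f(r)=\av{|df|^2}_r$, which agrees with the definition above up to a constant factor.

\begin{thmC}
Suppose that $\Ric\ge0$.
\begin{enumerate}[(a)]
\item Let $f\colon M\dashrightarrow X$ be a meromorphic map to a connected compact K\"ahler manifold, with $\rk f=\dim X$. If $\liminf_{r\to\infty} T_f(r)/r^2=0$, then $X$ is projective and rationally connected.
\item Let $f\colon M\dashrightarrow\PP^m$ satisfy $T_f(r)=O(\log r)$, as is the case when $f$ is defined by holomorphic functions of polynomial growth. Then the Zariski closure of the image of $f$ has dimension $\rk f$, and its smooth projective models are rationally connected.
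\end{enumerate}
\end{thmC}

For maps of order less than $2$ from $\CC^n$, part (a) is a theorem of Campana and Winkelmann \cite{CW}. We prove Corollary \ref{c:borel} and Theorem C in \S\ref{s:nonneg}. Related work and some remaining questions are discussed in \S\ref{s:concluding}.

\section{Jensen measures on geodesic balls}\label{s:jensen}

We call a function \emph{admissible} if it is locally a difference of two subharmonic functions, neither identically $-\infty$. Such a function is defined outside a polar set, and its Laplacian is a signed Radon measure. Throughout, $C$ denotes a constant that is independent of $r$ and of the parameter $\delta$ below, and may change from line to line.

\begin{lem}\label{l:remove}
Let $u$ be smooth outside a nowhere dense analytic subset $Z$ of an open set in $M$, and locally bounded above near $Z$. Suppose that $\Delta u\ge h-c$ outside $Z$, where $h\ge0$ and $c$ is continuous across $Z$. Then $u$ is admissible, $h$ is locally integrable, and $\Delta u\ge h-c$ as measures.
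\end{lem}

\begin{proof}
Locally we may add a smooth function to make $u$ subharmonic outside $Z$. Since $Z$ is closed and polar, the sum extends to a subharmonic function. Its Riesz measure dominates its own restriction to the complement of $Z$.
\end{proof}

Geodesic spheres need not be smooth, and we have no upper bound for their Poisson kernels. We therefore replace harmonic measure by a measure spread over a thin annulus. It can be thought of as the distribution of a Brownian particle that is killed at a rate blowing up at the outer boundary.

\begin{prop}\label{p:jensen}
Let $r\ge1$ and $0<\delta\le r/(1+\sqrt{K(r)})$, and put $r'=r+2\delta$. There is an absolutely continuous probability measure $\mu$ on $\{r<\rho<r+\delta\}$ with the following properties.
\begin{enumerate}[(a)]
\item Every admissible $U$ is $\mu$-integrable. If $\Delta U\ge\eta_+-\eta_-$ for positive Radon measures $\eta_\pm$, then
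\[
\av{\eta_+}_r-\av{\eta_-}_{r'}\le\int U\,d\mu+C,
\]
where $C$ depends only on $U$.
\item For every locally integrable $h\ge0$,
\[
\int\log h\,d\mu\le\log\big(\delta^{-2}\av{h}_{r'}\big)+\log(8n+4)+1 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi(t)=-2\log(1-t^2)$ for $0\le t<1$, with $\phi=0$ for $t\le0$ and $\phi=\infty$ for $t\ge1$. On $(0,1)$ we have $0\le\phi'\le4e^\phi$ and $\phi''\le8e^\phi$. Put
\[
w=\phi\Big(\frac{\rho-r}{\delta}\Big),\qquad
\chi=\begin{cases}(8n+4)\,\delta^{-2}e^{w}&\text{if }\rho>r,\\ 0&\text{if }\rho\le r.\end{cases}
\]
On $\{r\le\rho<2r\}$, the Laplacian comparison theorem gives
\[
\Delta\rho\le(2n-1)\frac{1+\sqrt{K(r)}}{r}\le\frac{2n-1}{\delta}
\]
as measures. Hence $\Delta w\le\chi$ on $B_{r+\delta}$. For $b>0$, let $w_b=\min(w,b)$, and let $\chi_b$ be defined like $\chi$ with $w_b$ in place of $w$. Then $w_b$ is Lipschitz, $\chi_b$ is bounded, and $\Delta w_b\le\chi_b$ on $M$.

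Choose a connected, smoothly bounded domain $E$ with $\{\rho\le r+\delta\}\subset E\Subset B_{r'}$, and let $G$ be its Green function. Let $\psi_b$ be the Dirichlet Green function of $-\Delta+\chi_b$ on $E$ with pole $o$, extended by zero. By the maximum principle, $\psi_b$ decreases as $b$ increases, and $g_r\le\psi_b\le G(o,\cdot)$. On $M$ we have
\[
\Delta\psi_b=\mu_b-[o],
\]
where $[o]$ is the unit mass at $o$, and $\mu_b$ is the sum of $\chi_b\psi_b$ and a positive measure on $\partial E$. As $\psi_b$ has compact support, $\mu_b$ is a probability measure. The function $\psi_b$ is Lipschitz away from $o$, and $w_b$ vanishes near $o$, so we may integrate by parts:
\begin{equation}\label{e:tight}
\int w_b\,d\mu_b=\int\psi_b\,d(\Delta w_b)\le\int\psi_b\chi_b\le1 .
\end{equation}

Let $\psi_\infty=\lim\psi_b$, and define $\mu=\chi\psi_\infty$ on $B_{r+\delta}$. For $0<c<b$, inequality \eqref{e:tight} gives $\mu_b(\{w>c\})\le1/c$, while on $\{w\le c\}$ the density of $\mu_b$ decreases to that of $\mu$. Thus $\mu_b\to\mu$ in total variation. So $\mu$ is a probability measure, $\int w\,d\mu\le1$, and $\Delta\psi_\infty=\mu-[o]$. Moreover $\psi_\infty=0$ almost everywhere on $\{\rho\ge r+\delta\}$, because $\chi_b\to\infty$ there and $\int\chi_b\psi_b\le1$.

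Since $\psi_\infty$ has compact support in $E$, we have $\int H\,d\mu=H(o)$ for every harmonic function $H$ on $E$, and $\psi_\infty$ agrees almost everywhere on $E$ with
\[
\psi=G(o,\cdot)-\int G(x,\cdot)\,d\mu(x).
\]
The function $\psi$ is subharmonic on $E\setminus\{o\}$ and harmonic on $B_r\setminus\{o\}$, so the inequalities $g_r\le\psi\le g_{r'}$ hold at every point of $E$. In particular the Green potential of $\mu$ is bounded.

Let $\pi$ be the harmonic measure of $B_1$ at $o$. Its Green potential on $E$ is the bounded function $G(o,\cdot)-g_1$. On $E$, an admissible $U$ is a harmonic function minus the Green potential of $\Delta U$. Hence $U$ is integrable for both $\mu$ and $\pi$, and Fubini's theorem gives
\[
\int U\,d\mu-\int U\,d\pi=\int_E(\psi-g_1)\,d(\Delta U).
\]
This proves (a), with $C=-\int U\,d\pi$. For (b), concavity of the logarithm gives
\begin{align*}
\int\log h\,d\mu&=\int\log(h/\chi)\,d\mu+\int\log\chi\,d\mu\\
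&\le\log\int_{E\setminus B_r}h\psi+\log\big((8n+4)\delta^{-2}\big)+1 .
\end{align*}
The last integral is at most $\av{h}_{r'}$, since $g_1=0$ outside $B_r$.
\end{proof}

\begin{cor}[First main theorem]\label{c:fmt}
If $U$ is admissible and bounded above, and $\Delta U\ge\eta_+-\eta_-$, then $\av{\eta_+}_r\le\av{\eta_-}_r+C$ for all $r\ge1$. In particular, $N_f(r,D)\le(\deg D)\,T_f(r)+C$.
\end{cor}

\begin{proof}
Apply Proposition \ref{p:jensen}(a) at a radius $t<r$ with $t+2\delta\le r$, and let $t$ increase to $r$, so that $g_t$ increases to $g_r$. For the last claim take $U=\log(|Q(F)|/|F|^{\deg D})$, where $Q$ defines $D$.
\end{proof}

To pass from $r'$ back to $r$ we will use the standard growth lemma of Borel.

\begin{lem}\label{l:growth}
If $\Phi\colon[1,\infty)\to[2,\infty)$ is nondecreasing, then $\Phi(r+r\Phi(r)^{-2})\le\Phi(r)+1$ outside a set of finite logarithmic measure.
\end{lem}

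\begin{proof}
If the inequality fails at $r$ and $i=\lfloor\Phi(r)\rfloor$, then $r$ lies within logarithmic distance $i^{-2}$ of the right endpoint of the interval $\{i\le\Phi<i+1\}$. Now sum over $i$.
\end{proof}

\section{Wronskian tensors}\label{s:wronskian}

In this section $f\colon M\dashrightarrow\PP^m$ is linearly nondegenerate and $m\ge1$. The space $V$ of linear forms on $\CC^{m+1}$ is then a space of sections of the line bundle $L=f^*\OO(1)$ on $M$. We give $L$ the metric $\|s\|=|s(F)|/|F|$, which is smooth away from the indeterminacy locus. Let $\Omega$ be the holomorphic cotangent bundle, with its metric normalized so that $|dz|=1$ on $\CC$.

\subsection{The osculating flag}
For $x\in M$ let
\[
V_j(x)=\{\,s\in V\mid \operatorname{ord}_xs\ge j\,\}.
\]
These are kernels of holomorphic maps from $V\otimes\OO_M$ to jet bundles of $L$, and they vanish at a general point for large $j$. Outside a proper analytic subset, on an open set $M^\circ$, all these maps have maximal rank, and we get a flag of subbundles
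\[
V\otimes\OO=V_0\supset V_1\supset\dots\supset V_\ell\supsetneq V_{\ell+1}=0 .
\]
Put $n_j=\rk(V_j/V_{j+1})$, so that $n_0=1$ and $n_1=\rk f$, and write
\[
m_j=\sum_{i\le j}n_i,\qquad \omega_j=\sum_{i\le j}i\,n_i .
\]
Thus $m_\ell=m+1$ and $\omega_\ell=\omega$.

On $M^\circ$ there are two kinds of holomorphic bundle maps,
\[
\sigma_j\colon V_j\to\Omega^{\otimes j}\otimes L
\qquad\text{and}\qquad
\beta_j\colon V_{j+1}\to(V/V_{j+1})\otimes\Omega .
\]
The first sends $s\in V_j(x)$ to its tensor of $j$th partial derivatives at $x$, and has kernel $V_{j+1}$. The second is the second fundamental form, obtained by differentiating a local section of $V_{j+1}$ as a $V$-valued function. Neither depends on a metric. The relation between them is classical in projective differential geometry; compare \cite{GH}.

\begin{lem}\label{l:flag}
The map $\beta_j$ takes values in $(V_j/V_{j+1})\otimes\Omega$, and
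\[
\sigma_{j+1}=-(\sigma_j\otimes1)\circ\beta_j .
\]
Consequently, for any Hermitian inner product on $V$, the operator norms of the $\sigma_j$ and the Hilbert--Schmidt norms of the $\beta_j$ satisfy
\begin{equation}\label{e:chain}
\|\sigma_j\|\le\|\sigma_0\|\,|\beta_0|\cdots|\beta_{j-1}| .
\end{equation}
\end{lem}

\begin{proof}
Choose coordinates and a trivialization of $L$, and let $x\mapsto s_x$ be a local holomorphic section of $V_{j+1}$. Then $(\partial^\alpha s_x)(x)=0$ for $|\alpha|\le j$. Differentiating in $x_a$ gives
\[
\Big(\partial^\alpha\frac{\partial s_x}{\partial x_a}\Big)(x)=-(\partial_a\partial^\alpha s_x)(x).
\]
For $|\alpha|<j$ the right side is zero, so $\partial s_x/\partial x_a\in V_j(x)$. For $|\alpha|=j$ we get the stated identity.
\end{proof}

In particular, $n_j=0$ forces $n_{j+1}=0$. So $n_j\ge1$ for all $j\le\ell$, which gives the bounds on $\ell$ and $\omega$ in the introduction.

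\subsection{The Wronskians and their Laplacians}
Regard $\sigma_i$ as an injective map on $V_i/V_{i+1}$. Using the inclusion
\[
\bigotimes_{i\le j}\det(V_i/V_{i+1})^*=\det(V/V_{j+1})^*\subset\Lambda^{m_j}V^*\otimes\OO,
\]
we obtain a nowhere vanishing section
\[
W_j=\bigotimes_{i\le j}\Lambda^{n_i}\sigma_i\quad\text{of}\quad
\Lambda^{m_j}V^*\otimes\mathcal T_j\otimes L^{m_j},\qquad
\mathcal T_j=\bigotimes_{i\le j}\Lambda^{n_i}(\Omega^{\otimes i}),
\]
over $M^\circ$. Note that $\mathcal T_j$ is a parallel summand of $\Omega^{\otimes\omega_j}$. We call $W=W_\ell$ the \emph{Wronskian tensor} of $f$. The line $\det(V/V_{j+1})^*$ defines the \emph{osculating map} $\gamma_j$ from $M^\circ$ to the space of lines in $\Lambda^{m_j}V^*$. Here $\gamma_0=f$, and $\gamma_\ell$ is constant. Unless we say otherwise, $V$ carries its standard inner product.

\begin{prop}\label{p:wronskian}
Each $W_j$ extends holomorphically to $M$, and each $\gamma_j$ extends meromorphically. Moreover:
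\begin{enumerate}[(a)]
\item $\|W_j\|\le(e_{\gamma_0}+\dots+e_{\gamma_{\ell-1}})^{\omega_j/2}$ on $M^\circ$.
\item The function $\log\|W_j\|$ is admissible. If $Z_j$ is the zero divisor of $W_j$, then
\[
\Delta\log\|W_j\|\ge e_{\gamma_j}+\nu_{Z_j}-m_je_f-\omega_j\theta .
\]
\item If $s_0,\dots,s_m$ is a basis of $V$ and $Y\subset M$ is an irreducible hypersurface, then
\[
\operatorname{ord}_YW\ge\sum_i\max(\operatorname{ord}_Ys_i-\ell,\,0).
\]
\end{enumerate}
\end{prop}

\begin{proof}
In local coordinates, the components of $W_j(s_1\wedge\dots\wedge s_{m_j})$ are the determinants $\det(\partial^{\alpha_a}s_b)$ in which exactly $n_i$ of the multi-indices $\alpha_a$ have length $i$, for each $i\le j$. Indeed, at $x\in M^\circ$ such a determinant depends only on the classes of the $s_b$ modulo $V_{j+1}(x)$, and the matrix is block triangular in a basis adapted to the flag. These determinants are holomorphic on the whole coordinate chart, so $W_j$ extends. They involve derivatives of order at most $\ell$, which gives (c).

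The tensor $W_j$ has rank one with respect to the factor $\Lambda^{m_j}V^*$. Since the local rings of $M$ are factorial, we can trivialize $L$ locally and write $W_j=\xi\otimes\tau$. Here $\xi$ is a holomorphic map to $\Lambda^{m_j}V^*$ whose components have no common factor, and $\tau$ is a holomorphic section of $\mathcal T_j$. Then $\xi$ represents $\gamma_j$, which is therefore meromorphic, and
\[
\log\|W_j\|=\log|\xi|+\log|\tau|-m_j\log|F| .
\]
Write $\tau=u\tau'$, where $u$ is a local equation of $Z_j$. Because $M$ is K\"ahler, the mean curvature of $\Omega$ is the negative of the Ricci tensor. The Bochner formula for holomorphic sections \cite[Ch.~III, \S1]{Ko} and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{e:bochner}
\Delta\log|\tau'|\ge-\omega_j\theta
\end{equation}
away from the zeros of $\tau'$. By Lemma \ref{l:remove} this holds everywhere, and (b) follows.

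The Pl\"ucker embedding is isometric for the Hilbert--Schmidt metric. Thus, for any inner product on $V$,
\begin{equation}\label{e:plucker}
|\beta_j|=\frac{|d\xi\bmod\xi|}{|\xi|}\quad\text{on }M^\circ .
\end{equation}
For the standard inner product, this says that $e_{\gamma_j}=2|\beta_j|^2$, and we also have $\|\sigma_0\|=1$. Now (a) follows from \eqref{e:chain} and $\|W_j\|\le\prod_{i\le j}\|\sigma_i\|^{n_i}$.
\end{proof}

\subsection{Dividing by a basis}\label{ss:basis}
Fix a basis $\mathcal B=(s_0,\dots,s_m)$ of $V$. For $j<\ell$, it determines Pl\"ucker coordinates $p_I=\xi(\bigwedge_{i\in I}s_i)$ of $\gamma_j$, where $|I|=m_j$ and $\xi$ is as above. For each $p_I$ that is not identically zero, define a function on $M$ by
\[
\lambda_I=\log\frac{|\xi|}{|p_I|}+c_I,
\]
with the constant $c_I$ chosen so that $\lambda_I\ge1$. Put $h_I=|\nabla\lambda_I|^2/\lambda_I^2$. The next lemma is the usual iterated logarithm computation, as in \cite{CG}.

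\begin{lem}\label{l:loglog}
The function $\lambda_I$ is admissible, and $\Delta\lambda_I\le e_{\gamma_j}$. The function $h_I$ is locally integrable, and $\av{h_I}_r\le\av{e_{\gamma_j}}_r+C$.
\end{lem}

\begin{proof}
The first claim is clear. Away from $\{p_I=0\}$,
\[
\Delta\big(\log|\xi|-\log\lambda_I\big)=(1-\lambda_I^{-1})\,e_{\gamma_j}+h_I\ge h_I .
\]
By Lemma \ref{l:remove}, the function $-\log\lambda_I\le0$ is admissible, and its Laplacian is at least $h_I-e_{\gamma_j}$. Now apply Corollary \ref{c:fmt}.
\end{proof}

The following estimate replaces the lemma on higher logarithmic derivatives. Its right side involves only first derivatives.

\begin{prop}\label{p:pointwise}
Outside a proper analytic subset of $M$,
\[
\frac{\|W\|}{\|s_0\|\cdots\|s_m\|}\le C\max_I|\nabla\lambda_I|^{\omega},
\]
where $I$ runs over the nonzero Pl\"ucker coordinates of $\gamma_0,\dots,\gamma_{\ell-1}$.
\end{prop}

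\begin{proof}
Fix $x\in M^\circ$ at which no $s_i$ and no nonzero $p_I$ vanishes. Give $V$ the inner product for which the vectors $s_i/\|s_i(x)\|$ are orthonormal, and mark the resulting norms at $x$ with a prime. Then
\[
\|\sigma_0\|'=\sqrt{m+1},\qquad
\|W\|'=\frac{\|W(s_0\wedge\dots\wedge s_m)(x)\|}{\|s_0(x)\|\cdots\|s_m(x)\|},
\]
and the last numerator is a fixed positive multiple of $\|W(x)\|$.

Write $\xi=\sum p_Is_I^*$ for a representative of $\gamma_j$, where the $s_I^*$ form the basis of $\Lambda^{m_j}V^*$ determined by $\mathcal B$. Choose $J$ with $p_J\not\equiv0$. Then
\[
d\xi-\xi\,d\log p_J=\sum_{p_I\not\equiv0}p_I\,d\log(p_I/p_J)\,s_I^* .
\]
The $s_I^*$ are orthogonal for the new inner product, so \eqref{e:plucker} yields
\[
|\beta_j|'\le\max_I|d\log(p_I/p_J)|=\max_I|\nabla\lambda_I-\nabla\lambda_J|\le2\max_I|\nabla\lambda_I| .
\]
This bound does not involve the numbers $\|s_i(x)\|$. Finally, \eqref{e:chain} gives
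\[
\|W\|'\le\prod_j(\|\sigma_j\|')^{n_j}\le(m+1)^{(m+1)/2}\big(2\max_I|\nabla\lambda_I|\big)^\omega . \qedhere
\]
\end{proof}

\section{Second main theorems}\label{s:smt}

In this section we prove Theorems A and B. Both follow from one integrated estimate for $W$.

\subsection{The integrated estimate}
We keep the notation of \S\ref{s:wronskian}.

\begin{prop}\label{p:main}
Let $\mathcal B_1,\dots,\mathcal B_p$ be bases of $V$. Let $a\in\mathbb R$, and let $\eta$ be a positive Radon measure with $\av{\eta}_r=O(1+T_f(r))$. Suppose there is an admissible function $U$ such that $\Delta U\ge a\,e_f-\eta-\omega\theta$ and
\[
U\le\max_i\log\frac{\|W\|}{\prod_{s\in\mathcal B_i}\|s\|}+C\quad\text{almost everywhere.}
\]
Then, outside a set of finite logarithmic measure,
\[
a\,T_f(r)+\omega\log r\le\av{\eta}_r+\omega R(r)+O(S_f(r)).
\]
\end{prop}

\begin{proof}
Let $\lambda_I$ and $h_I$ run over the functions of \S\ref{ss:basis} for all the bases $\mathcal B_i$. Put
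\[
\lambda=\sum_I\lambda_I,\qquad h=\sum_{j<\ell}e_{\gamma_j}+\sum_Ih_I,\qquad
\Phi(r)=2+\av{h}_r+\av{\eta}_r+R(r).
\]
Take $r$ outside the exceptional set of Lemma \ref{l:growth}. Write $\Phi=\Phi(r)$ and $K=K(r)$, and let $\mu$ be the measure of Proposition \ref{p:jensen} for
\[
\delta=\frac{r}{2\Phi^2(1+\sqrt K)} .
\]
Then $\Phi(r')\le\Phi+1$. Since $e_f=e_{\gamma_0}$, each of $T_f$, $R$, $\av{\eta}$ and $\av{e_{\gamma_j}}$ increases by at most $1$ between $r$ and $r'$. Part (b) of that proposition gives
\begin{equation}\label{e:logh}
\int\log h\,d\mu\le-2\log r+C\log(\Phi+K).
\end{equation}

We first bound $\Phi$. Apply Proposition \ref{p:jensen}(a) to $\log\|W_j\|$. By Proposition \ref{p:wronskian}(a),(b) and \eqref{e:logh},
\[
\av{e_{\gamma_j}}_r\le m_jT_f(r)+\omega_jR(r)+C\log(\Phi+K).
\]
Together with Lemma \ref{l:loglog} and the hypothesis on $\eta$, this gives
\[
\Phi+K\le C\big(T_f(r)+R(r)+K\big)+C\log(\Phi+K).
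\]
The last term is at most $\frac12(\Phi+K)$ plus a constant, so
\begin{equation}\label{e:phi}
\log(\Phi+K)=O(S_f(r)).
\end{equation}

Next, apply Proposition \ref{p:jensen}(a) to each $-\lambda_I$. This gives $\int\lambda\,d\mu\le C\Phi$, and hence $\int\log\lambda\,d\mu\le\log(C\Phi)$. Since $|\nabla\lambda_I|^2\le\lambda^2h$, Proposition \ref{p:pointwise} shows that
\[
U\le\omega\log\lambda+\tfrac{\omega}{2}\log h+C
\]
almost everywhere. By \eqref{e:logh} and \eqref{e:phi}, we get $\int U\,d\mu\le-\omega\log r+O(S_f(r))$. On the other hand, Proposition \ref{p:jensen}(a) gives
\[
a\,T_f(r)-\av{\eta}_r-\omega R(r)\le\int U\,d\mu+C . \qedhere
\]
\end{proof}

\subsection{Hyperplanes}
We can now follow Cartan's argument.

\begin{proof}[Proof of Theorem A]
Let $s_j\in V$ define $H_j$. For each $J\subset\{1,\dots,q\}$ with $|J|\le m$, complete $(s_j)_{j\in J}$ to a basis $\mathcal B_J$. By general position and compactness, there is $c>0$ such that at each point of $\PP^m$ at most $m$ of the $\|s_j\|$ are smaller than $c$. Each $\|s\|$ is also bounded above, so
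\[
\min_J\prod_{s\in\mathcal B_J}\|s\|\le C\prod_{j=1}^q\|s_j\| .
\]
Thus $U=\log\|W\|-\sum_j\log\|s_j\|$ satisfies the upper bound in Proposition \ref{p:main}.

At most $m$ of the $s_j$ vanish along any irreducible hypersurface of $M$, and these belong to one basis $\mathcal B_J$. By Proposition \ref{p:wronskian}(c),
\[
\sum_jf^*H_j-Z_\ell\le\sum_j(f^*H_j)^{[\ell]},
\]
where the superscript denotes truncation. Let $\eta$ be the measure of the divisor on the right. Then $\av{\eta}_r=\sum_jN_f^{[\ell]}(r,H_j)$, which is $O(1+T_f(r))$ by Corollary \ref{c:fmt}. Since $\Delta\log\|s_j\|=\nu_{f^*H_j}-e_f$, Proposition \ref{p:wronskian}(b) gives
\[
\Delta U\ge(q-m-1)\,e_f-\eta-\omega\theta .
\]
Now apply Proposition \ref{p:main}.
\end{proof}

\begin{ex}
Let $M=\CC^n$, let $f$ be given by all monomials $z^\alpha$ with $|\alpha|\le d$, and take the $q=m+1$ coordinate hyperplanes. Then $\ell=d$ and $\omega=\sum_\alpha|\alpha|$. The counting function of $z^\alpha$ is $|\alpha|\log r$, and truncation has no effect. So the coefficient of $\log r$ in Theorem A cannot be increased.
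\end{ex}

\begin{ex}
Let $M$ be $\PP^1$ with $q\ge3$ points removed, with its complete metric of curvature $-1$, and let $f$ be the inclusion. Then $\omega=1$, and we take $\theta=1$. The total masses of $\theta$ and $e_f$ are $2\pi(q-2)$ and $2\pi$. As $M$ is parabolic, $(g_r-g_1)/\sup(g_r-g_1)$ tends to $1$ pointwise, so $R(r)/T_f(r)\to q-2$. Thus the term $\omega R(r)$ is attained asymptotically for the $q$ omitted points.
\end{ex}

\subsection{Hypersurfaces}
For $t\ge1$, let $f_t$ be the map given by $F^{\otimes t}$, regarded as a map to the projectivized linear span of its image. It is linearly nondegenerate, and $e_{f_t}=t\,e_f$. Its space of linear forms is the degree $t$ part $A_t$ of the homogeneous coordinate ring of the Zariski closure $X$ of the image of $f$. The reduction from hypersurfaces to hyperplanes by a choice of bases of $A_t$ is due to Corvaja--Zannier \cite{CZ}, Evertse--Ferretti \cite{EF} and Ru \cite{Ru}. We use a simple form of it.

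\begin{proof}[Proof of Theorem B]
We may assume $q>k+1$. Replacing equations by their powers, we may also assume that the $D_j$ are defined by forms $Q_j$ of one degree $d$. Put $v_t=\dim A_{td}$.

Let $J\subset\{1,\dots,q\}$ have $k+1$ elements. The $Q_j$ with $j\in J$ have no common zero on $X$. So they generate a polynomial ring $P$ over which $\bigoplus_tA_{td}$ is a finite module. Choose a maximal family of homogeneous elements $b_1,\dots,b_e$ that is linearly independent over $P$. The quotient by $\bigoplus_i Pb_i$ is a torsion module, so
\[
v_t=e\,t^k/k!+O(t^{k-1}).
\]
The elements $b_i\prod_{j\in J}Q_j^{c_j}$ of degree $td$ are linearly independent, and their number is also $e\,t^k/k!+O(t^{k-1})$. By symmetry, the sum of the exponents of each $Q_j$ over these elements is $(1+o(1))\,t\,v_t/(k+1)$. Fix $t$ so large that, for every $J$, this sum is at least
\[
\kappa=\frac{t\,v_t}{k+1+\varepsilon/2},
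\]
and complete these elements to a basis $\mathcal B_J$ of $A_{td}$.

Write $\|Q_j\|=|Q_j(F)|/|F|^d$. At each point of $X$, at most $k$ of these norms are smaller than a fixed positive constant. Hence
\[
\min_J\prod_{s\in\mathcal B_J}\|s\|\le C\prod_{j=1}^q\|Q_j\|^\kappa .
\]
Let $W$ and $\omega$ now refer to $f_{td}$, and put $U=\log\|W\|-\kappa\sum_j\log\|Q_j\|$. By Proposition \ref{p:wronskian}(b),
\[
\Delta U\ge d\,(\kappa q-t\,v_t)\,e_f-\kappa\sum_j\nu_{f^*D_j}-\omega\theta .
\]
By Corollary \ref{c:fmt}, we may apply Proposition \ref{p:main} to $f_{td}$. Dividing by $\kappa d$ and dropping the term $\omega\log r$ gives
\[
(q-k-1-\varepsilon/2)\,T_f(r)\le\frac1d\sum_jN_f(r,D_j)+C\big(R(r)+S_f(r)\big).
\]
Finally, $CS_f(r)\le\frac\varepsilon2T_f(r)+C'\big(R(r)+\log(2+K(r))\big)$ for a suitable $C'$.
\end{proof}

\section{Nonnegative Ricci curvature}\label{s:nonneg}

From now on $\Ric\ge0$ and $\theta=0$. For a linearly nondegenerate map with $m\ge1$, the case $q=0$ of Theorem A reads
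\begin{equation}\label{e:q0}
\omega\log r\le(m+1)\,T_f(r)+O\big(\log(2+T_f(r))\big)
\end{equation}
outside the exceptional set. Since $T_f$ is nondecreasing, it follows that $T_f(r)\to\infty$ and $S_f(r)=o(T_f(r))$.

\subsection{Defects and omitted hyperplanes}
The deductions here are the classical ones.

\begin{proof}[Proof of Corollary \ref{c:borel}]
For (a), divide the inequality of Theorem A by $T_f(r)$.

For (b), suppose that $u_0+\dots+u_p=0$ is a shortest relation among nonzero multiples of the given functions. Then $p\ge2$, and $(u_1:\dots:u_p)$ is a linearly nondegenerate map to $\PP^{p-1}$. It omits $p+1$ hyperplanes in general position, which contradicts (a).

For (c), we may assume $p\ge2$. Let $s_1,\dots,s_{m+p}$ define the hyperplanes, and group the indices according to proportionality of the functions $s_j(F)/s_1(F)$. Any $m+2$ of the $s_j$ satisfy a linear relation with all coefficients nonzero. By (b), no class meets such a set of indices in exactly one element. So the complement of each class has at most $m$ elements, and each class has at least $p$. There are therefore at most $1+m/p$ classes. Since the $s_j$ span all linear forms, the image spans a projective subspace of dimension at most $m/p$.
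\end{proof}

\subsection{Rational connectedness}
We use the following part of \cite[Criterion 1.1]{CDP}: if a projective manifold $X$ is not rationally connected, then for some $p\ge1$ the sheaf $\Omega_X^p$ has a pseudoeffective invertible subsheaf. Pulling back such a subsheaf is the idea of \cite{CW}. Proposition \ref{p:jensen} lets us carry it out on $M$.

\begin{proof}[Proof of Theorem C]
(a) Suppose the conclusion fails. Then there are $p\ge1$, a pseudoeffective line bundle $\mathcal L$, and a nonzero section $\zeta$ of $\Omega_X^p\otimes\mathcal L^{-1}$. For projective $X$ this is the criterion above. Otherwise $X$ has a nonzero holomorphic $2$-form by Kodaira's theorem, and we take $\mathcal L$ trivial.

Give $\mathcal L$ a singular metric with plurisubharmonic local weights, and put $U=\log|f^*\zeta|$, using the dual metric on $\mathcal L^{-1}$. Locally $U=\log|\tau|+\varphi$, where $\tau$ is a holomorphic $p$-form and $\varphi$ is plurisubharmonic. This description holds across the indeterminacy locus as well. Indeed, that locus has codimension at least two, the bundle $f^*\mathcal L$ extends across it because $f$ is meromorphic, and then $\tau$ and $\varphi$ extend too. Since $\rk f=\dim X$, we have $\tau\not\equiv0$ and $\varphi\not\equiv-\infty$. As in \eqref{e:bochner}, $U$ is subharmonic.

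The local weights of $\mathcal L$ are bounded above, so $U\le\frac p2\log|df|^2+C$. Proposition \ref{p:jensen} with $\delta=r$ gives
\[
-C\le\int U\,d\mu\le\frac p2\log\frac{T_f(3r)}{r^2}+C
\]
for all $r\ge1$. This contradicts the hypothesis.

(b) If $f$ is defined by a global holomorphic tuple $F$ with $|F|\le C(1+\rho)^d$, then $\Delta\log|F|\ge e_f$. Proposition \ref{p:jensen}(a) with $\delta=r$ gives $T_f(r)\le d\log r+C$.

Now assume only that $T_f(r)\le d\log r+C$ for some $d>0$, and that $f$ is not constant. Let $X$ be the Zariski closure of its image, with homogeneous coordinate ring $\bigoplus A_t$, and put $k=\rk f$. Applying \eqref{e:q0} to $f_t$ and letting $r\to\infty$ shows that the average of the vanishing orders of $f_t$ is at most $td$. So at least half of them are at most $2td$. Near a general point, $f$ factors through a submersion onto an open subset of $\CC^k$. Hence at most $\binom{k+j}{k}$ of the vanishing orders are at most $j$. It follows that $\dim A_t=O(t^k)$, so $\dim X=k$.

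Let $\widetilde X$ be a smooth projective model of $X$, and let $\tilde f\colon M\dashrightarrow\widetilde X$ be the induced map, which has rank $k$. The birational map $X\dashrightarrow\widetilde X$ is given by a tuple $Q$ of forms of some degree $t$. The function $\log(|Q(F)|/|F|^t)$ is bounded above, and its Laplacian is at least $e_{\tilde f}-t\,e_f$. By Corollary \ref{c:fmt}, $T_{\tilde f}(r)=O(\log r)$, and (a) applies.
\end{proof}

\section{Concluding Remarks}\label{s:concluding}

The filtration of a linear system by vanishing order at a moving point has been combined with positivity of the tangent bundle before, in the compact case. Ran and Clemens \cite{RC} bound degrees of Fano varieties using sheaves of differential operators. Lyu and Zhang \cite{LZ} use the jet filtration and slope semistability to bound spaces of anticanonical sections, and Datar and Seshadri \cite{DS} use exterior powers of jet bundles to prove a volume comparison. Inequality \eqref{e:q0} is a noncompact counterpart of such arguments. The additional ingredient needed for value distribution is Proposition \ref{p:pointwise}, which allows us to divide $W$ by a basis. For holomorphic functions of polynomial growth, the bound $\dim X\le n$ contained in Theorem C(b) also follows from Wang's dimension estimate \cite{Wa}.

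We have not proved a logarithmic derivative lemma for arbitrary jet differentials, since Proposition \ref{p:pointwise} uses the special structure of Wronskians. It would be interesting to know whether every jet differential on a projective manifold that vanishes on an ample divisor pulls back to zero on a complete K\"ahler manifold with $\Ric\ge0$. This would transfer known degeneracy theorems for entire curves to such sources.

Finally, one may ask whether every holomorphic map from a complete K\"ahler manifold with $\Ric\ge0$ to a compact Kobayashi hyperbolic manifold is constant. Corollary \ref{c:borel}(c) gives a logarithmic instance. The general question seems much harder: applied to the projection $X\times\CC\to X$, a positive answer would show that no Calabi--Yau manifold $X$ is hyperbolic.

\end{document}
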